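\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{\bf Remark}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\H}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bT}{\mathbb T}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\1}{\mathbf 1}
\newcommand{\msi}{\par\medskip\noindent}

\begin{document}

\title{Spiralling tetrahedral points of $2$-dimensional minimal sets for elliptic integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
By J. Taylor's theorem, a soap film in $\R^3$ is locally $C^{1+\alpha}$-equivalent to a minimal cone. We show that this fails when area is replaced by an elliptic integrand, even one that is real analytic, independent of the position, and arbitrarily close to area. Near a point where four chambers of a nearly isotropic minimal partition meet, the interface stays close to a regular tetrahedral cone that turns with the logarithm of the scale. We compute the angular velocity to first order, and find integrands for which it never vanishes. For these, no blow-up limit at such a point is a cone. The proof follows G. David's method: we correct the density, and prove decay with competitors built on a net of curves.

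\msi{\bf R\'esum\'e en Fran\c cais.}
Nous montrons que le th\'eor\`eme de J. Taylor ne s'\'etend pas aux int\'egrandes elliptiques, m\^eme analytiques et tr\`es proches de l'aire. Pr\`es d'un point quadruple, l'interface reste proche d'un c\^one t\'etra\'edral qui tourne avec le logarithme de l'\'echelle. Nous calculons sa vitesse angulaire au premier ordre, et construisons des exemples o\`u aucune limite par explosion n'est un c\^one.

\msi{\bf Key words/Mots cl\'es.}
Minimal sets, elliptic integrands, Plateau's laws, tangent cones.

\tableofcontents

\part{Description of the results}

\section{Introduction}

This paper concerns the singular points of soap films in $\R^3$ when the surface tension depends on the direction of the tangent plane, as it does between the grains of a crystal. Almgren's memoir \cite{Alm} already allows such energies, and proves that minimizers are smooth almost everywhere when the integrand is elliptic. We ask whether Plateau's laws describe the remaining points.

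For the area, the answer is J. Taylor's theorem \cite{Ta}. The minimal cones are the planes, the cones of type $\bY$ (three half planes at equal angles), and the cones of type $\bT$ (over the edges of a regular tetrahedron). Near each of its points, an almost minimal set is the image of one of them by a $C^{1+\alpha}$ diffeomorphism. Other proofs and extensions are given in \cite{D1}, \cite{D2} and \cite{CES}, and the behavior along a boundary curve is studied in \cite{D3} and \cite{DG}.

This theory starts from the monotonicity of density, which makes every blow-up limit a cone. Allard \cite{All} showed that the usual monotonicity formula is special to the area and its linear images; see \cite{DR} for a recent account of the anisotropic theory. In the plane one can do without it, and Franceschi, Pratelli and Stefani \cite{FPS} prove that anisotropic minimizing clusters are made of finitely many $C^1$ arcs that meet by threes. In $\R^3$, Lawlor and Morgan \cite{LM} give sufficient conditions for a polyhedral cone to be minimal. As far as we know, it was open whether Taylor's theorem holds for elliptic integrands, or even whether blow-up limits are cones. We shall see that both answers are negative.

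\subsection{Almost minimal partitions}

Let $\varphi$ be a smooth even function on the unit sphere $\S$, and set
\begin{equation}\label{Phi}
\Phi(y)=|y|\,\big(1+\varphi(y/|y|)\big)\quad\text{and}\quad \delta=\|\varphi\|_{C^3(\S)}.
\end{equation}
We always take $\delta$ small, so $\Phi$ is a uniformly convex norm, that is, an elliptic integrand.

Consider a partition $E=(E_1,\dots,E_N)$ of an open set $U\subset\R^3$ into sets of locally finite perimeter, called chambers. Let $\Sigma_{ij}$ be the intersection of the reduced boundaries of $E_i$ and $E_j$, and $\nu$ its unit normal, pointing into $E_j$. The energy of $E$ in a set $A$ is
\begin{equation}
J(E,A)=\sum_{i<j}\int_{\Sigma_{ij}\cap A}\Phi(\nu)\,d\H^2 .
\end{equation}

\begin{defi}
The partition $E$ is \underline{$\Lambda$-minimal} in $U$ when
\begin{equation}\label{min}
J(E,B)\le J(E',B)+\Lambda\sum_i|E_i\triangle E'_i|
\end{equation}
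for every ball $B\Subset U$ and every partition $E'$ that equals $E$ outside a compact subset of $B$. It is \underline{almost minimal} if this holds for some $\Lambda\ge 0$, and \underline{minimal} if it holds with $\Lambda=0$.
\end{defi}

Clusters that minimize $J$ with prescribed volumes are locally almost minimal (see \cite{Alm} or Chapter 29 of \cite{Ma}). Denote by $\ol E_i$ the closed support of $\1_{E_i}dx$ in $U$. The \underline{interface} $\Sigma$ is the set of points that lie in at least two $\ol E_i$, and a \underline{quadruple point} is a point that lies in at least four. When $E$ is minimal, $\Sigma$ is a minimal set for $\Phi$ in the sense of Almgren; we recall why in Section~\ref{S2}.

\subsection{Quadruple points without tangent cones}

A blow-up limit of $E$ at $x$ is a limit in $L^1_{loc}$ of partitions $r_k^{-1}(E-x)$, with $r_k\to0$. We call it a cone when it is invariant under dilations. Here is the main result.

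\begin{thm}\label{tmain}
There is a nonempty $C^1$-open set of smooth even functions $\psi$ on $\S$ such that the following holds for $\varphi=t\psi$, when $N\geq 4$ and $t>0$ is small enough, depending on $\psi$ and $N$.
\begin{itemize}
\item[(a)] Some minimal partition of the unit ball has a quadruple point.
\item[(b)] If $x$ is a quadruple point of any almost minimal partition $E$, no blow-up limit of $E$ at $x$ is a cone. In particular $E$ has infinitely many blow-up limits at $x$, and no $C^1$ diffeomorphism defined near $x$ maps $\Sigma$ to a cone and $x$ to its vertex.
\end{itemize}
\end{thm}

Since the set is open, we can take for $\psi$ a polynomial, and then $\Phi$ is real analytic on $\R^3\setminus\{0\}$. The topological part of Plateau's laws does survive (Remark~\ref{rholder}). We make no claim about the $C^1$ regularity of triple lines away from the quadruple points.

\subsection{Decay of the excess and rotation of the approximating cone}

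Theorem~\ref{tmain} will come from a description of quadruple points that is valid for all nearly isotropic integrands. Let $q_1,\dots,q_4$ be the vertices of a regular tetrahedron centered at $0$, with edges of length $1$. Our model is the partition $M$ whose chambers are
\begin{equation}\label{model}
M_i=\big\{x\in\R^3\,;\,\la q_i,x\ra>\la q_j,x\ra\text{ for }j\ne i\big\}.
\end{equation}
Its interface $X$ is a cone of type $\bT$. The face $X_{ij}$ has the unit normal $n_{ij}=q_j-q_i$, and is a sector of angle $\ell=\arccos(-1/3)$.

When only $E_1,\dots,E_4$ meet $B(x,r)$, we define the excess
\begin{equation}\label{excess}
f(r)=\min_{R\in O(3)}\ r^{-2}\sum_{i<j}\int_{\Sigma_{ij}\cap B(x,r)}|\nu-Rn_{ij}|^2\,d\H^2 .
\end{equation}
Next let $T$ be any cone of type $\bT$ centered at $0$. Call $\xi_1,\dots,\xi_4$ the unit vectors of its singular rays, set $\nu_{ab}=\xi_a\times\xi_b/|\xi_a\times\xi_b|$, and define
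\begin{equation}\label{Omega}
\Omega_\varphi(T)=\frac1{4\ell}\sum_{a\ne b}\la\nabla\varphi(\nu_{ab}),\xi_a\ra\,\xi_a ,
\end{equation}
where we sum over ordered pairs. We write $[\omega]$ for the linear map $y\mapsto\omega\times y$.

\begin{thm}\label{trot}
For $N\ge4$ and $\varepsilon>0$ there is $\delta_0>0$ with the following property. Suppose that $0<\delta\le\delta_0$, and let $x$ be a quadruple point of an almost minimal partition. Then some neighborhood of $x$ meets only four chambers and contains no other quadruple point. For all small $r$, the minimum in \eqref{excess} is reached at a unique $R(r)$, and in $B(x,r)$ the sets $\Sigma$ and $x+R(r)X$ lie within $\varepsilon r$ of each other. Moreover
\begin{equation}\label{fsmall}
f(r)\le C\delta^2,
\end{equation}
where $C$ depends at most on $N$, and
\begin{equation}\label{law}
\big\|R(tr)R(r)^{-1}-I-(\log t)\,[\Omega_\varphi(R(r)X)]\big\|\le\varepsilon\delta
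\quad\text{for } \tfrac12\le t\le1 .
\end{equation}
\end{thm}

Thus $\Omega_\varphi$ is, to first order, the angular velocity of the cone in the variable $\log r$.

The plan of the proof is taken from David \cite{D3}. There the density is not monotone for balls centered off the boundary curve. He adds a term (the area of a shade) that makes it constant on the model sets. He then proves that the corrected excess decays, by selecting a net of curves in a sphere, spanning it with harmonic graphs, and gluing in a thin annulus. Finally the excess controls the motion of the approximating cone.

We go through the same three steps. Our correction is a flux through the sphere, as in the paired calibrations of \cite{LM} and \cite{Br}; see \cite{FHLS} for the use of such fluxes to measure tilt. We run the comparison in a blow-up argument, in the manner of \cite{Si} and \cite{CES}. What changes is that the correction cannot be exact. It leaves a force of size $\delta$ on the four rays. This force resonates with the infinitesimal rotations of $X$, and creates a term $r\log r$ in the harmonic graphs.

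\subsection{Notation}

\noindent $C$ is a constant that may depend on $N$, and $B_r=B(0,r)$;

\noindent $K=X\cap\S$ is the union of the six arcs $K_{ij}=X_{ij}\cap\S$;

\noindent $n$ stands for $n_{ij}$ on $\Sigma_{ij}$ or $X_{ij}$, and integrals over $\Sigma$, $X$ or $K$ are sums over $i<j$;

\noindent $z_\omega(x)=\la\omega\times x,n\ra$ is the normal displacement of $X$ under the infinitesimal rotation $[\omega]$.

\section{Almost minimal partitions and their limits}\label{S2}

We first list standard facts, whose proofs are the same as for the area (Chapters 21 and 30 of \cite{Ma}). If $E$ is $\Lambda$-minimal, $B(x,r)\Subset U$ and $\Lambda r\le1$, then
\begin{equation}\label{dens}
\H^2(\Sigma\cap B(x,r))\le Cr^2,\quad\text{and}\quad |E_i\cap B(x,r)|\ge C^{-1}r^3\ \text{ when }x\in\ol E_i .
\end{equation}
For the lower bound, one gives $E_i\cap B(x,s)$ to the chamber with which it shares the most interface, and applies the isoperimetric inequality. It follows that $\Sigma$ equals $\bigcup\Sigma_{ij}$ up to an $\H^2$-null set.

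Next suppose that $E^k$ is $\Lambda_k$-minimal for $\Phi_k$, with $\Lambda_k\to0$ and $\Phi_k\to\Phi$. A subsequence converges in $L^1_{loc}$ to a minimal partition for $\Phi$. The energies converge weakly as measures, and by \eqref{dens} the sets $\ol E{}^k_i$ and $\Sigma^k$ converge locally for the Hausdorff distance. If the limit consists of two half spaces in some ball, then in any smaller ball and for $k$ large only two chambers are present. In this case the regularity theorem for elliptic integrands \cite{Alm}, \cite{Bo} says that
\begin{equation}\label{flat}
\text{$\Sigma^k$ is a $C^1$ graph in the smaller ball, and tends to the plane in $C^1$ norm.}
\end{equation}

Here is how we shall produce competitors. Let $\chi_1,\dots,\chi_N$ be integer valued $BV$ functions with $\sum\chi_i=1$, and put $x$ in $E'_i$ when $i$ is the first index such that $\chi_i(x)\ge1$. Then, up to a null set,
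\begin{equation}\label{comp}
\text{the interfaces of $E'$ lie in the union of the jump sets of the $\chi_i$.}
\end{equation}
For instance, let $F$ be a Lipschitz deformation in a ball, and let $\chi_i$ be the image of the current $\1_{E_i}$ by $F$. The interfaces of $E'$ lie in $F(\Sigma)$, and so the interface of a minimal partition is an Almgren minimal set.

By \cite{Ta}, a nontrivial cone that is a minimal partition for the area therefore has $m=2$, $3$ or $4$ chambers. It is given by \eqref{model} for the vertices $q_1,\dots,q_m$ of a regular simplex, and its density increases with $m$.

\begin{lem}\label{tkkm}
If, as above, $E^k$ converges near the origin to such a cone, then for $k$ large the $m$ corresponding sets $\ol E{}^k_i$ have a common point.
\end{lem}

Take the simplex with vertices $sq_1,\dots,sq_m$, where $s>0$ is small. Its face with vertices $sq_i$, $i\in I$, lies at positive distance from the limit chambers of index $j\notin I$. For $k$ large it is thus covered by the $\ol E{}^k_i$, $i\in I$. The Knaster--Kuratowski--Mazurkiewicz lemma gives a common point. \qed

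\medskip
The next lemma is a version for partitions of Theorem 1.9 in \cite{D1}.

\begin{lem}\label{tbern}
A nontrivial minimal partition of $\R^3$ for the area is a translate of one of these cones.
\end{lem}

By the monotonicity of density, any blow-in limit is a minimal cone, say with $m$ chambers. By Lemma~\ref{tkkm}, $m$ of the $\ol E_i$ meet at some point $x$. By \eqref{dens}, the blow-up limits at $x$ have at least $m$ chambers. Hence the density is constant on the balls centered at $x$, and $E-x$ is a cone. \qed

\begin{rem}\label{rholder}
By Lemma~\ref{tbern} and compactness, if $\delta$ is small then $\Sigma$ is as close as we wish, in every small ball centered on it, to a plane or a set of type $\bY$ or $\bT$. This is the assumption of the main theorem of \cite{DDT}. So $\Sigma$ is locally biH\"older equivalent to one of these sets.
\end{rem}

\part{Decay for the corrected energy}

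\section{The correction term}

The six edge lengths of a tetrahedron can be varied independently to first order. So we can choose $p_1,\dots,p_4\in\R^3$ such that $|p_i-q_i|\le C\delta$ and $\la p_j-p_i,n_{ij}\ra=\Phi(n_{ij})$. Set
\begin{equation}\label{g}
g_{ij}=D\Phi(n_{ij})-(p_j-p_i).
\end{equation}
Then $g_{ji}=-g_{ij}$, $g_{ij}\perp n_{ij}$, and $|g_{ij}|\le C\delta$. Taylor's formula for $\varphi$ yields
\begin{equation}\label{taylor}
\Phi(y)-\la p_j-p_i,y\ra=\la g_{ij},y\ra+(1+O(\delta))\,\big(|y|-\la n_{ij},y\ra\big)
\quad\text{for }y\in\R^3 .
\end{equation}

Let $E$ have four chambers, and let $Z_i$ be the trace of $E_i$ on $\partial B_r$. By the divergence theorem, for almost every $r$,
\begin{equation}\label{flux}
\sum_{i<j}\int_{\Sigma_{ij}\cap B_r}\la p_j-p_i,\nu\ra=\sum_i\int_{Z_i}\la p_i,x/r\ra .
\end{equation}
This holds for any vectors $p_i$. Call the right-hand side $\mathcal F(Z)$. The corrected energy is
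\begin{equation}\label{corr}
J(E,B_r)-\mathcal F(Z)=\int_{\Sigma\cap B_r}\Big\{\frac{1+O(\delta)}2\,|\nu-n|^2+\la g,\nu-n\ra\Big\}.
\end{equation}
It vanishes for $M$ and all its translates, so the ball does not need to be centered at the vertex.

It is sometimes better to index the faces by their two rays. We write $g^{ab}$ for $g_{ij}$ when $n_{ij}=\nu_{ab}$. For a fixed $a$, the three $\nu_{ab}$ are of the form $n_{ij},n_{jl},n_{li}$, so the corresponding differences of the $p_i$ add up to $0$. Hence
\begin{equation}\label{Omegag}
\Omega_\varphi(X)=\frac1{4\ell}\sum_{a\ne b}\la g^{ab},\xi_a\ra\,\xi_a .
\end{equation}

\section{A net of curves on the sphere}

Let $P$ be the orthogonal projection on the tangent plane to $\partial B_r$. For a partition $Z$ of $\partial B_r$, with interfaces $Z_{ij}$ and unit conormal $\mu$ pointing into $Z_j$, set
\begin{equation}
G(Z)=\sum_{i<j}\int_{Z_{ij}}\big(|Pn_{ij}|-\la\mu,n_{ij}\ra\big)\,d\H^1 .
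\end{equation}
The integrand is nonnegative. Let $E$ be almost minimal with four chambers, and let $Z(r)$ be its trace on $\partial B_r$. For almost every $r$, $\Sigma\cap\partial B_r$ has finite length, it is the union of the $Z_{ij}$ up to an $\H^1$-null set, and $\mu=P\nu/|P\nu|$. We only use such radii. Since $|P\nu||Pn|-\la P\nu,Pn\ra\le1-\la\nu,n\ra$, the coarea formula gives
\begin{equation}\label{coarea}
\int_0^sG(Z(r))\,dr\le\frac12\int_{\Sigma\cap B_s}|\nu-n|^2 .
\end{equation}

Now normalize so that $r=1$. Let $\sigma>0$ be a small absolute constant, and consider the four spherical disks of radius $\sigma$ centered at the vertices of $K$. We assume that each disk meets only the same three chambers as for $M$. We also assume that outside the concentric disks of radius $\sigma/2$, $\Sigma\cap\S$ consists of six arcs, that are $C^1$-close to those of $K$ and separate the same chambers. By \eqref{dens} and \eqref{flat}, this holds when $E$ is close enough to $M$ and $\Lambda$ is small. Inside the disks we simplify $Z$, by the selection of curves used in \cite{D3}.

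\begin{lem}\label{tnet}
There is a partition $Z'$ of $\S$, equal to $Z$ outside the disks, whose interfaces are six simple curves $\gamma_{ij}$ that meet by threes at one point of each disk, and such that
\begin{equation}\label{net}
G(Z')\le CG(Z)\quad\text{and}\quad\H^2(\{Z\ne Z'\})\le CG(Z)^2 .
\end{equation}
\end{lem}

Let $D$ be one of the closed disks. The compact set $\Sigma\cap D$ meets $\partial D$ at three points, and it separates from each other in $D$ the three remaining arcs of $\partial D$. Hence the three points lie in the same component of $\Sigma\cap D$ (see \cite{Ne}). A continuum of finite length is arcwise connected \cite{Fa}, so $\Sigma\cap D$ contains three simple arcs that go from a common point to these three points, and are otherwise disjoint. They cut $D$ into three regions, which we label as on $\partial D$. This defines $Z'$.

Call $L_1$ the length of the part of $\Sigma\cap\S$ that we dropped. Call $L_2$ the length of the part of the net where the labels on the two sides are not the same for $Z$ and $Z'$, and set $A=\H^2(\{Z\ne Z'\})$. In a given disk, the six vectors $\pm n_{ij}$ that can occur are almost tangent to $\S$ and make angles at least $\pi/3$. So $\mu$ cannot be close to two of them, and
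\begin{equation}\label{L2}
L_2\le C\,(G(Z)+G(Z')).
\end{equation}
The functions $\1_{Z_i}-\1_{Z'_i}$ are supported in the disks, and jump on a set of length at most $L_1+L_2$. By the isoperimetric inequality $A\le C(L_1+L_2)^2$. Since $A\le C\sigma^2$, we also get that
\begin{equation}\label{A}
A\le C\sigma(L_1+L_2).
\end{equation}
Finally, the divergence theorem on $\S$ says that
\[
\sum_{i<j}\int_{Z_{ij}}|Pn_{ij}|\,d\H^1=G(Z)+2\sum_i\int_{Z_i}\la q_i,x\ra\,d\H^2 ,
\]
and similarly for $Z'$. We subtract, use the fact that $1-\sigma\le|Pn_{ij}|\le1$ in the disks, and find that
\begin{equation}
G(Z')+\tfrac12L_1\le G(Z)+\sigma L_2+2A .
\end{equation}
If $\sigma$ is small, \eqref{L2} and \eqref{A} let us absorb the last two terms. Thus $G(Z')+L_1+L_2\le CG(Z)$, and \eqref{net} follows. \qed

\begin{lem}\label{tparam}
Suppose that $G(Z)\le h^2\le1$. Then $\la n_{ij},\cdot\ra$ oscillates by at most $Ch$ on $\gamma_{ij}$. If in addition $|\la n_{ij},\cdot\ra|\le h$ at some point of each $\gamma_{ij}$, the net has a Lipschitz parameterization $x\mapsto x+w(x)$ by $K$, with $\|w\|_{H^1(K)}\le Ch$.
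\end{lem}

Parameterize $\gamma=\gamma_{ij}$ by arc length, in such a way that $\mu=\gamma\times\gamma'$. The integrand of $G(Z')$ is then $|n\times\gamma|-\la\gamma',n\times\gamma\ra$. Set $u=\la n,\gamma\ra$, and let $\vartheta$ be the longitude of $\gamma$ around $n$. By \eqref{net},
\begin{equation}\label{tilt1}
\int\Big\{|u'|^2+\big|\sqrt{1-u^2}\,\vartheta'-1\big|^2\Big\}\le Ch^2 .
\end{equation}
The curve stays near $K_{ij}$, so $\int\vartheta'$ is bounded. By \eqref{tilt1} the length of $\gamma$ is bounded too, and the first claim follows by Cauchy--Schwarz.

With the extra assumption, $|u|\le Ch$ on all the curves. Each triple point then lies within $Ch$ of three planes of $X$, hence within $Ch$ of a vertex of $K$. Also $\int|\vartheta'-1|^2\le Ch^2$, so the length of $\gamma$ is $\ell+O(h)$. We parameterize $\gamma_{ij}$ by $K_{ij}$ at constant speed, and the bound on $w$ follows from \eqref{tilt1}. \qed

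\section{Harmonic graphs over a tetrahedral cone}

Let $\cV$ be the space of families $\zeta_{ij}=-\zeta_{ji}\in H^1(K_{ij})$ such that
\begin{equation}\label{V}
\zeta_{ij}+\zeta_{jl}+\zeta_{li}=0\ \text{ at the common vertex of $K_{ij}$, $K_{jl}$ and $K_{li}$.}
\end{equation}
The normal part $\la w,n\ra$ of a continuous field $w\in H^1(K,\R^3)$ lies in $\cV$. Conversely, there is a linear operator $\mathcal E$ from $\cV$ to these fields, bounded for both the $L^2$ and $H^1$ norms, such that
\begin{equation}\label{lift}
\la\mathcal E\zeta,n\ra=\zeta .
\end{equation}
Indeed, parameterize the three arcs that leave a vertex by the distance $s$ to that vertex, and set $V(s)=\frac23(\zeta_{ij}n_{ij}+\zeta_{jl}n_{jl}+\zeta_{li}n_{li})(s)$. By \eqref{V}, $\la V(0),n\ra=\zeta(0)$ on each of the three arcs. Add to $\zeta n$ the field $V-\la V,n\ra n$, multiplied by a cut-off function of $s$, and do this at each vertex.

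Choose an $L^2$-orthonormal basis of eigenfunctions for the form $\int_K|\zeta'|^2$ on $\cV$, and write the eigenvalues as $\lambda^2$, $\lambda\geq 0$. The next computation is the usual one for equilateral graphs \cite{vB}; see also \cite{CES}.

\begin{lem}\label{tspec}
Either $\lambda=0$, or $\lambda=1$, or $\lambda\ge\pi/\ell>1$. The eigenfunctions with $\lambda=1$ are the $z_\omega$, and $\int_Kz_\omega^2=2\ell|\omega|^2$.
\end{lem}

An eigenfunction satisfies $\zeta''=-\lambda^2\zeta$, and at each vertex the three functions in \eqref{V} have the same outgoing derivative. So the derivative of $\zeta^{ab}$ in the direction from $\xi_a$ to $\xi_b$ defines a continuous function $y$ on $K$. It satisfies $y''=-\lambda^2y$, and by \eqref{V} its outgoing derivatives at each vertex add up to $0$.

Suppose that $0<\lambda\ell<\pi$. Then $y$ is determined by the four numbers $y_a=y(\xi_a)$, and the last condition reads $\sum_{b\ne a}y_b=3\cos(\lambda\ell)\,y_a$. Hence $3\cos(\lambda\ell)=-1$, so $\lambda=1$, and the eigenspace has dimension at most $3$. It contains the $z_\omega$. By symmetry $\int_Kz_\omega^2$ is a multiple of $|\omega|^2$, and the trace of this form is $\int_K|x\times n|^2=6\ell$. \qed

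\medskip
Now give ourselves vectors $g_{ij}=-g_{ji}\perp n_{ij}$ and a radius $\rho>1$, and set
\begin{equation}\label{Q}
Q(v)=\int_{X\cap B_\rho}\Big\{\frac12|\nabla v|^2-\la g,\nabla v\ra\Big\}.
\end{equation}
Let $\Omega$ be the right-hand side of \eqref{Omegag}, and write $\alpha=\pi/\ell-1$ and $v_s(x)=v(sx)/s$.

\begin{lem}\label{tlin}
Let $v$ lie in $H^1$ of each face of $X\cap B_\rho$, with $v(r\,\cdot)\in\cV$ for almost every $r$. Suppose that $Q(v)\le Q(\wt v)$ whenever
\begin{equation}\label{var}
\wt v(x)=v(x)+\chi(|x|)\,\zeta(x/|x|),\quad\text{with }\chi\in C^\infty_c(0,\rho)\text{ and }\zeta\in\cV .
\end{equation}
Then there are $\omega_0\in\R^3$ and a function $v^*$ such that, in $L^2(X\cap B_1)$, $\|\nabla v^*\|\le C|g|$ and
\begin{equation}\label{lin}
\big\|\nabla\big(v_s-v^*-z_{\omega_0+\Omega\log s}\big)\big\|\le Cs^\alpha\big(\|\nabla v\|+|g|\big)
\quad\text{for }0<s\le1 .
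\end{equation}
\end{lem}

On a face with rays $\xi_a$ and $\xi_b$, call $\eta_a$ and $\eta_b$ the inner unit conormals along these rays. We integrate by parts the linear term of $Q$. Up to a term that depends only on the values of $v$ on $\partial B_\rho$, it equals $\int_0^\rho\mathcal L(v(r\,\cdot))\,dr$, where
\[
\mathcal L(\zeta)=\sum_{a<b}\Big\{\la g^{ab},\eta_a\ra\,\zeta^{ab}(\xi_a)+\la g^{ab},\eta_b\ra\,\zeta^{ab}(\xi_b)\Big\}
\]
is a linear form on $\cV$ with norm at most $C|g|$. Let $\zeta$ belong to our basis, and let $c(r)$ be the corresponding coefficient of $v(r\,\cdot)$. By minimality,
\[
-(rc')'+\lambda^2c/r+\mathcal L(\zeta)=0 .
\]
The solutions with finite energy are
\begin{equation}\label{ode}
c(r)=c_0r^\lambda+\frac{\mathcal L(\zeta)}{1-\lambda^2}\,r\ \text{ if }\lambda\ne1,
\qquad c(r)=c_0r+\frac{\mathcal L(\zeta)}2\,r\log r\ \text{ if }\lambda=1 .
\end{equation}

Let us compute the logarithmic terms. Since $\xi_a\times\nu_{ab}=-\eta_a$ and $\xi_b\times\nu_{ab}=\eta_b$, the contribution of our face to $\mathcal L(z_\omega)$ is the scalar product of $\omega$ with
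\[
-\la g^{ab},\eta_a\ra\eta_a+\la g^{ab},\eta_b\ra\eta_b=\la g^{ab},\xi_a\ra\xi_a-\la g^{ab},\xi_b\ra\xi_b .
\]
So $\mathcal L(z_\omega)=4\ell\la\Omega,\omega\ra$, and by Lemma~\ref{tspec} the logarithmic terms add up to $(\log|x|)\,z_\Omega(x)$. The series $\zeta^*=\sum_{\lambda\ne1}(1-\lambda^2)^{-1}\mathcal L(\zeta)\,\zeta$ converges in $\cV$, and its sum has norm at most $C|g|$. Set
\[
v^*(x)=|x|\,\zeta^*(x/|x|)+(\log|x|)\,z_\Omega(x).
\]
Then $v^*_s=v^*+z_{\Omega\log s}$. By \eqref{ode}, $v-v^*$ is the sum of a function which is constant on each face, some $z_{\omega_0}$, and homogeneous functions of degrees $\lambda\ge1+\alpha$. Their gradients are orthogonal, and \eqref{lin} follows. \qed

\section{A competitor built on the net}

\begin{pro}\label{tblow}
Let $E^k$ be $\Lambda_k$-minimal in $B_4$ for $\Phi_k$, with four chambers, and converge to $M$ in $L^1(B_4)$. Suppose that $h_k\to0$, that $\Lambda_k=o(h_k^2)$, and that
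\begin{equation}\label{hk}
\delta_k\le h_k\quad\text{and}\quad\int_{\Sigma^k\cap B_3}|\nu-n|^2\le C_0h_k^2 .
\end{equation}
Then along a subsequence the $g^k_{ij}/h_k$ have limits $g_{ij}$, and there is a function $v$ that satisfies the assumptions of Lemma~\ref{tlin} for some $\rho>1$, and such that
\begin{equation}\label{conv}
\frac{\nu-n}{h_k}\,\H^2_{|\Sigma^k_{ij}}\to-\nabla v\,\H^2_{|X_{ij}}
\quad\text{and}\quad
\frac{|\nu-n|^2}{h_k^2}\,\H^2_{|\Sigma^k_{ij}}\to|\nabla v|^2\,\H^2_{|X_{ij}}
\end{equation}
weakly as measures in $B_\rho$.
\end{pro}

We extract subsequences freely, and start with one for which $g^k/h_k$ converges.

\msi{\bf Step 1. We adjust the center.}
Let $x$ lie in a compact part of the open face $X_{ij}\cap B_3$. By \eqref{flat}, for $k$ large there is a unique $y\in\Sigma^k_{ij}$ near $x$, with the same norm and the same longitude around $n_{ij}$. Set $u^k_{ij}(x)=\la n_{ij},y\ra$. Then $u^k$ tends to $0$ in $C^1$, and
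\begin{equation}\label{grad}
\nabla u^k(x)=-(\nu(y)-n)+o(|\nu(y)-n|).
\end{equation}
Let $c^k_{ij}$ be the average of $u^k_{ij}$ on a fixed disk. By \eqref{hk} and Poincar\'e, $(u^k-c^k)/h_k$ is bounded in $H^1$ on compact parts of the faces.

By \eqref{coarea} and Fatou's lemma, we can find $r\in(1,2)$ and a subsequence for which $G(Z^k(r))\le Ch_k^2$, and $|u^k_{ij}-c^k_{ij}|\le Ch_k$ at the midpoint of each $rK_{ij}$. By Lemma~\ref{tparam}, $|\la n_{ij},\cdot\ra-c^k_{ij}|\le Ch_k$ on the whole curve $\gamma_{ij}$. We evaluate at the triple points, and get that
\[
c^k_{ij}+c^k_{jl}+c^k_{li}=O(h_k).
\]
Define $a_k$ by $\la n_{1j},a_k\ra=c^k_{1j}$ for $j=2,3,4$. Then $a_k\to0$, and $\la n_{ij},a_k\ra=c^k_{ij}+O(h_k)$ for all $i,j$. We replace $E^k$ with $E^k-a_k$. This does not affect \eqref{conv}, and now $c^k=O(h_k)$.

\msi{\bf Step 2. We define $v$.}
We may assume that $u^k/h_k$ converges to some $v$, weakly in $H^1$ and strongly in $L^2$ on compact parts of the faces in $B_2$. By \eqref{grad},
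\begin{equation}\label{lsc}
\int_{X_{ij}\cap O}|\nabla v|^2\le\liminf_{k\to\infty}\ h_k^{-2}\int_{\Sigma^k_{ij}\cap O}|\nu-n|^2
\end{equation}
for open sets $O\subset B_2$. In particular $v$ lies in $H^1$ of each face of $X\cap B_2$. The measures $\H^2_{|\Sigma^k}$ converge to $\H^2_{|X}$, which does not charge the rays. So \eqref{grad} and Cauchy--Schwarz give the first half of \eqref{conv}.

By Fatou again, for almost every $r<2$ there is a subsequence for which $G(Z^k(r))\le C_rh_k^2$, and $u^k/h_k$ tends to $v$ locally uniformly on the open arcs of $rK$. Lemma~\ref{tparam} gives nets parameterized by $x+w_k(x)$, $x\in rK$, with $w_k/h_k$ bounded in $H^1$. We may assume that $w_k/h_k$ converges uniformly to some $w\in H^1(rK,\R^3)$. Then $\la w,n\ra=v$ on $rK$, and hence $v(r\,\cdot)\in\cV$.

From now on we fix such a radius $\rho\in(1,2)$, with its subsequence and its functions $w_k$ and $w$.

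\msi{\bf Step 3. We span the net.}
Let $\wt v$ be as in \eqref{var}; the choice $\wt v=v$ is allowed. For $0<r\le\rho$ and $\theta\in K$, set
\[
W(r\theta)=\mathcal E[\wt v(r\,\cdot)](\theta)+\frac r\rho\Big(w(\rho\theta)-\mathcal E[v(\rho\,\cdot)](\theta)\Big).
\]
This is an $H^1$ field on $X\cap B_\rho$, whose traces from the different faces agree on the rays. It equals $w$ on $\rho K$, and $\la W,n\ra=\wt v$ by \eqref{lift}.

We glue it to $w_k$ in an annulus of width $s_k=\|w_k/h_k-w\|_{L^2}+1/k$. Let $\beta_k$ vanish on $[0,\rho-s_k]$, increase linearly to $\beta_k(\rho)=1$, and set
\[
W_k(r\theta)=h_kW(r\theta)+\beta_k(r)\,(w_k-h_kw)(\rho\theta).
\]
The Dirichlet integral of the last term is $O(s_kh_k^2)$, so
\begin{equation}\label{strong}
W_k/h_k\to W\ \text{ strongly in }H^1,\quad\text{and}\quad W_k=w_k\ \text{ on }\rho K .
\end{equation}
After a truncation and an approximation that preserve \eqref{strong}, we may assume that $W_k$ is Lipschitz and $|W_k|\le1/4$. Set $F_k(x)=x+W_k(x)$.

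Let $Z'$ be the partition of $\partial B_\rho$ given by the net. For each $i$, the region $Z'_i$ and the images by $F_k$ of the three faces $X_{ij}\cap B_\rho$ form a closed integral current. It bounds a compactly supported, integer valued $BV$ function. We add $\1_{E^k_i\setminus B_\rho}$ to this function and call the result $\chi_i$. Each face was used twice with opposite orientations, so $\sum\chi_i=1$, and \eqref{comp} gives a competitor.

The interfaces of this competitor lie in the union of $\Sigma^k\setminus\ol B_\rho$, of $F_k(X\cap B_\rho)$, and of the subset $\{Z\ne Z'\}$ of $\partial B_\rho$. By \eqref{net}, this last set has area $O(h_k^4)$. Set $N_k=\partial_1F_k\times\partial_2F_k$, in orthonormal coordinates of the face oriented by $n$. By \eqref{min},
\begin{equation}\label{compare}
J(E^k,B_\rho)\le\int_{X\cap B_\rho}\Phi_k(N_k)+o(h_k^2).
\end{equation}

\msi{\bf Step 4. We compare the corrected energies.}
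Our four currents are closed, so as in \eqref{flux}
\[
\sum_{i<j}\int_{X_{ij}\cap B_\rho}\la p_j-p_i,N_k\ra=\mathcal F(Z')=\mathcal F(Z)+O(h_k^4).
\]
We subtract this from \eqref{compare} and use \eqref{taylor}. The tangential part of $N_k$ is $-\nabla\la W_k,n\ra+O(|\nabla W_k|^2)$. The number $|N_k|-\la n,N_k\ra$ is always at most $C|\nabla W_k|^2$, and it equals $\frac12|\nabla\la W_k,n\ra|^2+O(|\nabla W_k|^3)$. By \eqref{strong} and dominated convergence, the right-hand side divided by $h_k^2$ tends to $Q(\wt v)$.

For the left-hand side we use \eqref{corr} and the first half of \eqref{conv}. We get that
\begin{equation}\label{limsup}
\limsup_{k\to\infty}\ \frac1{2h_k^2}\int_{\Sigma^k\cap B_\rho}|\nu-n|^2-\int_{X\cap B_\rho}\la g,\nabla v\ra\le Q(\wt v).
\end{equation}
With \eqref{lsc}, this shows that $Q(v)\le Q(\wt v)$. When $\wt v=v$, \eqref{limsup} and \eqref{lsc} give the second half of \eqref{conv}. Proposition~\ref{tblow} follows. \qed

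\section{Where we prove the decay and follow the rotation}

We now prove Theorem~\ref{trot}. Let $0$ be a quadruple point of a $\Lambda$-minimal partition of $U$. Say that $r$ is admissible when $B_{r/\delta}\subset U$ and $\Lambda r\le\delta^3$; all small radii are admissible.

Consider any sequence of such situations with $\delta_k\to0$, and admissible radii $r_k$. Dilate so that $r_k=3$. A subsequence converges to a minimal partition of $\R^3$ for the area, which by \eqref{dens} has a quadruple point at $0$. By Lemma~\ref{tbern}, and after we renumber the chambers, this limit is $R_\infty M$ for some $R_\infty\in O(3)$. For $k$ large only four chambers meet $B_4$, and the matrix
\begin{equation}\label{matrix}
A(r)=r^{-2}\int_{\Sigma\cap B_r}\nu\otimes n ,
\end{equation}
computed for $E^k$ at $r=r_k$, tends to $\ell R_\infty$. Here we used the identity $\sum_{i<j}n_{ij}\otimes n_{ij}=2I$. Also $f(r_k)\to0$, because the areas converge.

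Minimizing in \eqref{excess} amounts to maximizing the scalar product of $R$ with $A(r)$. So when $A(r)$ is invertible, the unique minimizer $R(r)$ is the orthogonal factor in its polar decomposition. Since our sequence was arbitrary, we get the following when $\delta$ is small. For every admissible $r$, $R(r)$ is well defined, and in $B_{4r/3}$ the chambers and the interface of $E$ are as close as we wish to those of $R(r)M$. In particular $\partial B_r$ contains no quadruple point. It remains to prove \eqref{fsmall} and \eqref{law}.

\msi{\bf The decay.}
We claim that there are constants $\theta\in(0,1)$ and $C_1$ such that, if $\delta$ is small enough and $r$ is admissible,
\begin{equation}\label{decay}
f(\theta r)\le\tfrac12\big(f(r)+\delta^2\big)+C_1\delta^2 .
\end{equation}
Take a sequence as above, and apply isometries so that $R(r_k)=I$. Proposition~\ref{tblow} applies, with $h_k^2=f(r_k)+\delta_k^2$ and $C_0=9$. For $0<s\le1$, we try the rotation $\exp(h_k[\omega_0+\Omega\log s])$ in the definition of $f(s)$. By \eqref{conv} and \eqref{lin}, along a subsequence,
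\[
\limsup_{k\to\infty}h_k^{-2}f(s)\le\big\|\nabla(v_s-z_{\omega_0+\Omega\log s})\big\|^2
\le C_1\Big(s^{2\alpha}+\lim_{k\to\infty}h_k^{-2}\delta_k^2\Big),
\]
where $C_1$ does not depend on the sequence. Choose $s$ so that $C_1s^{2\alpha}\le1/4$, and take $\theta=s/3$. With these constants, no sequence of counterexamples to \eqref{decay} can exist, and the claim follows. Since $f$ is bounded by \eqref{dens}, we can iterate \eqref{decay} and get \eqref{fsmall} for $r$ small.

\msi{\bf The rotation.}
Now take a sequence as above for which \eqref{fsmall} holds at $r_k$, and apply Proposition~\ref{tblow} with $h_k=\delta_k$. By \eqref{Omegag}, the vector $\Omega$ of Lemma~\ref{tlin} is the limit of $\Omega_{\varphi_k}(X)/\delta_k$. Write $\nu=n+(\nu-n)$ in \eqref{matrix}. By \eqref{conv},
\[
A(s)=S_k(s)-\delta_k\int_{X\cap B_1}\nabla v_s\otimes n+o(\delta_k),
\]
where $S_k(s)$ is symmetric and tends to $\ell I$. This is locally uniform in $s\in(0,1]$. Hence
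\begin{equation}\label{polar}
R(s)=I+\delta_k[\Pi(v_s)]+o(\delta_k),
\end{equation}
where $[\Pi(v)]$ denotes the antisymmetric part of $-\ell^{-1}\int_{X\cap B_1}\nabla v\otimes n$. Since $\nabla z_\omega=-\omega\times n$, we have $\Pi(z_\omega)=\omega$. By \eqref{lin},
\[
\big|\Pi(v_{ts})-\Pi(v_s)-\Omega\log t\big|\le Cs^\alpha\quad\text{for }\tfrac12\le t\le1 .
\]
Fix $s$ so that $Cs^\alpha\le\varepsilon/2$; this choice does not depend on the sequence. By \eqref{polar}, $\Omega_{\varphi_k}(R(s)X)=\delta_k\Omega+o(\delta_k)$, and \eqref{law} holds at the radius $s$ for $k$ large.

Thus, if $\delta$ is small enough, \eqref{law} holds at $sr/3$ whenever $r$ is admissible and satisfies \eqref{fsmall}. This covers all small radii, and Theorem~\ref{trot} follows. \qed

\part{Integrands without tetrahedral tangent cones}

\section{An angular velocity that never vanishes}

\begin{pro}\label{tex}
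There is a smooth even function $\psi$ on $\S$ such that $\Omega_\psi(T)\ne0$ for every cone $T$ of type $\bT$ centered at $0$.
\end{pro}

We start from a function for which $\Omega$ vanishes on three circles of cones. Then we perturb it so that a drift appears, at the second order, along each circle.

Set $\tau_\varphi=4\ell\,\Omega_\varphi$. It is linear in $\varphi$, and
\begin{equation}\label{equiv}
\tau_\varphi(-T)=\tau_\varphi(T),\qquad\tau_\varphi(RT)=R\,\tau_{\varphi\circ R}(T)\ \text{ for }R\in SO(3).
\end{equation}
We shall identify $T$ and $-T$. For a face of $T$, let $m$ be a unit vector on its bisector, and $d$ a unit vector of its plane that is orthogonal to $m$. By \eqref{Omega}, this face contributes
\begin{equation}\label{face}
\sigma\big(\la\nabla\varphi,m\ra\,d+\la\nabla\varphi,d\ra\,m\big)
\end{equation}
to $\tau_\varphi(T)$. Here $\nabla\varphi$ is computed at a unit normal $\nu$ of the face, and the sign of $\sigma=\pm2\sqrt2/3$ depends only on the orientation of $(m,d,\nu)$.

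\msi{\bf The unperturbed function.}
Fix a vertical unit vector $e$, identify $e^\perp$ with $\mathbb C$, and set $\psi_0(\nu)=\la\nu,e\ra^4$. Choose direct orthonormal coordinates in which the $\xi_a$ are the vectors $(\pm1,\pm1,\pm1)/\sqrt3$ with an even number of minus signs, and write $e=(x,y,z)$ in these coordinates. For $\xi_1=(1,1,1)/\sqrt3$, the $\nu_{1b}$ are the cyclic permutations of $(0,1,-1)/\sqrt2$, and
\begin{align*}
\sum_{b\ne1}\la\nabla\psi_0(\nu_{1b}),\xi_1\ra&=\sqrt6\,(x+y+z)(x-y)(y-z)(z-x)\\
&=3\sqrt2\,\big\la\xi_1,e\times(x^3,y^3,z^3)\big\ra .
\end{align*}
The other rays are obtained by symmetry, and $\sum\xi_a\otimes\xi_a=\frac43I$. Hence
\begin{equation}\label{tau0}
\tau_{\psi_0}(T)=4\sqrt2\ e\times(x^3,y^3,z^3).
\end{equation}
This vector is always horizontal. It vanishes when $e$ is a critical point of $x^4+y^4+z^4$ on $\S$, that is, when $e$ lies on a rotation axis of the cube. Such an axis has order $p=2$, $3$ or $4$. For each $p$ we get one circle of zeros $T_\theta$, where $T_\theta$ is the image of $T_0$ by the rotation of angle $\theta$ around $e$.

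The cones near this circle are the $\exp([\rho])T_\theta$, where $\rho$ is small and horizontal. By \eqref{tau0},
\begin{equation}
\tau_{\psi_0}(\exp([\rho])T_\theta)=H_\theta\,\rho+O(|\rho|^2),
\end{equation}
where $H_\theta$ is, up to a constant factor and conjugation by a quarter turn, the spherical Hessian of $x^4+y^4+z^4$. This Hessian is $-4I$ for $p=4$ and $\frac83I$ for $p=3$. For $p=2$ and $e=(1,1,0)/\sqrt2$, it has the eigenvalue $4$ on $(1,-1,0)$ and $-2$ on $(0,0,1)$. So $H_\theta$ is invertible.

\msi{\bf Reduction to the three circles.}
We take $\psi=\psi_0+\epsilon\psi_1+\epsilon^2\psi_2$, with $\epsilon>0$ small. We shall make sure that on the three circles
\begin{equation}\label{hor}
c(\theta):=\tau_{\psi_1}(T_\theta)\ \text{ is horizontal.}
\end{equation}
Suppose that $\tau_\psi$ vanishes at some cone. This cone is $\exp([\rho])T_\theta$ for some small $\rho$, and the horizontal part of the equation yields
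\[
\rho=\epsilon\rho_1+O(\epsilon^2),\quad\text{where }\rho_1=-H_\theta^{-1}c(\theta).
\]
The function $\psi_0$ does not contribute to the vertical part. By \eqref{equiv} and \eqref{hor}, this part is $\epsilon^2\big(D(\theta)+\la e,\tau_{\psi_2}(T_\theta)\ra\big)+O(\epsilon^3)$, where
\begin{equation}\label{D}
D(\theta)=\la e,\tau_{L\psi_1}(T_\theta)\ra+\la e,\rho_1\times c(\theta)\ra,
\quad\text{with } L\psi_1(\nu)=\la\rho_1,\nu\times\nabla\psi_1(\nu)\ra .
\end{equation}
So it is enough to arrange \eqref{hor} and
\begin{equation}\label{goal}
D(\theta)+\la e,\tau_{\psi_2}(T_\theta)\ra\ne0\ \text{ on the three circles.}
\end{equation}
Notice that $D$ is quadratic in $\psi_1$.

The normals of $T_\theta$ have the following heights $|\la\nu,e\ra|$. For $p=4$, four of them have height $1/\sqrt2$ and two have height $0$. For $p=3$, three have height $\sqrt{2/3}$ and three have height $0$. For $p=2$, one has height $1$, one has height $0$, and four have height $1/2$.

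Call a face \underline{upright} when one of $m$ and $d$ is horizontal and its normal is not vertical. Suppose that this normal has longitude $\vartheta$ and latitude $s$. Let $\psi_E$ and $\psi_N$ be the eastward and northward components of $\nabla\psi_1$ along this parallel, and set
\[
Y(\vartheta)=\psi_E\sin s+i\psi_N .
\]
Then $L\psi_1=-\la\rho_1,Ye^{i\vartheta}\ra$ on the parallel. By \eqref{face}, the contributions of the face to the vertical part of $c$, to the horizontal part of $c$, and to the first term of \eqref{D} are, in this order,
\begin{equation}\label{up}
\sigma\,\partial_\vartheta\psi_1,\qquad-\sigma\,\ol Ye^{i\vartheta},\qquad
-\sigma\,\big\la\rho_1,\partial_\vartheta(Ye^{i\vartheta})\big\ra .
\end{equation}

\msi{\bf The circles with $p=3$ and $p=4$.}
The $p$ faces whose normals have a positive height are upright. We use their upper normals, whose longitudes are $\theta+2\pi j/p$ for a suitable origin of $\theta$. By symmetry, $\sigma$ is the same for all of them. Let $\psi^{(p)}$ be an even function, supported very near the corresponding parallels, for which
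\[
Y(\vartheta)=e^{-i(p-1)\vartheta}+i\,e^{i(p-1)\vartheta}.
\]
It exists because the real part of $Y$ has mean value $0$. Take $\psi_1=\psi^{(p)}$ and sum \eqref{up} over the $p$ faces. Only the frequencies that are multiples of $p$ remain. Thus \eqref{hor} holds on this circle,
\[
c(\theta)=-\sigma p\,e^{ip\theta},\quad\text{and}\quad\sum\partial_\vartheta(Ye^{i\vartheta})=-p^2e^{ip\theta}.
\]
Here $H_\theta=\kappa I$ for some $\kappa\ne0$, so $\rho_1=\kappa^{-1}\sigma p\,e^{ip\theta}$ is parallel to $c$, and
\begin{equation}\label{D34}
D(\theta)=\kappa^{-1}\sigma^2p^3\ne0 .
\end{equation}

\msi{\bf The circle with $p=2$.}
We may assume that the horizontal normal of $T_\theta$ is $e^{i\theta}$. The corresponding face is upright. The face with normal $e$ has $\{m,d\}=\{\pm e^{i\theta},\pm ie^{i\theta}\}$, and its contribution \eqref{face} is horizontal for every $\varphi$. The vectors $e^{i\theta}$ and $ie^{i\theta}$ are also the eigenvectors of $H_\theta$; call $\kappa_1$ and $\kappa_2$ the eigenvalues.

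Let $\psi^{(2)}$ be even, supported very near the poles and the equator, and on each parallel a linear combination of $\cos\vartheta$ and $\sin\vartheta$. We choose its gradient at $e$ real, and such that the face with normal $e$ contributes $(-\sin\theta+i\cos\theta)e^{i\theta}$ to $c$. On the equator we require that
\[
\psi^{(2)}=0\quad\text{and}\quad\sigma\psi_N=\sin\vartheta-\cos\vartheta ,
\]
which is compatible with evenness. Take $\psi_1=\psi^{(2)}$. By \eqref{up}, \eqref{hor} holds on this circle, and
\[
c(\theta)=(-1+i)\sin\theta\ e^{i\theta},\qquad\rho_1=(\kappa_1^{-1}-i\kappa_2^{-1})\sin\theta\ e^{i\theta}.
\]
The two terms of \eqref{D} are
\[
\sin\theta\,\Big(\frac{\sin\theta-\cos\theta}{\kappa_1}+\frac{\sin\theta+\cos\theta}{\kappa_2}\Big)
\quad\text{and}\quad\sin^2\theta\,\Big(\frac1{\kappa_1}-\frac1{\kappa_2}\Big).
\]
Hence $D(\theta)-\kappa_1^{-1}$ is a linear combination of $\cos2\theta$ and $\sin2\theta$. We choose $\psi_2$ even, supported very near the equator, and such that $\sigma\partial_\vartheta\psi_2=\kappa_1^{-1}-D$ on the equator. By the first formula of \eqref{up}, the left-hand side of \eqref{goal} is then $\kappa_1^{-1}\neq 0$.

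\msi{\bf We put the pieces together.}
Take $\psi_1=\psi^{(2)}+b\,(\psi^{(3)}+\psi^{(4)})$, with $b$ large. Because of the supports, nothing changes on the circle with $p=2$. On the circle with $p=3$ or $4$, only $\psi^{(2)}$ and $\psi^{(p)}$ contribute. There the vertical part of $\tau_{\psi^{(2)}}(T_\theta)$ is a combination of $\cos\theta$ and $\sin\theta$ that has period $2\pi/p$. So it vanishes, and \eqref{hor} holds. By \eqref{D34}, the left-hand side of \eqref{goal} is $\kappa^{-1}\sigma^2p^3b^2+O(b)$. We fix $b$ so large that it does not vanish, and then take $\epsilon$ small. Proposition~\ref{tex} follows. \qed

\section{The proof of Theorem~\ref{tmain}}

The set of cones of type $\bT$ centered at $0$ is compact, so the functions $\psi$ that satisfy the conclusion of Proposition~\ref{tex} form a $C^1$-open set. Let $\psi$ be one of them, and take $\varphi=t\psi$. There is a constant $c>0$, independent of $t$, such that $|\Omega_\varphi(T)|\ge c\delta$ for all $T$.

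We start with (b). Let $0$ be a quadruple point of $E$. We apply Theorem~\ref{trot} with $\varepsilon=c/10$ and find that, if $t$ is small enough,
\begin{equation}\label{turn}
\|R(r/2)-R(r)\|\ge c\delta/2\quad\text{for all small }r .
\end{equation}
Suppose that $r_k^{-1}E$ converges to a cone. By \eqref{flux}, the matrix \eqref{matrix} can be written as
\[
A(r)=r^{-2}\sum_i\int_{Z_i(r)}\frac xr\otimes q_i\quad\text{for almost every }r .
\]
So the functions $s\mapsto A(sr_k)$ converge in $L^1_{loc}(0,+\infty)$ to a constant matrix. This matrix is close to $\ell\,O(3)$, hence invertible. We can choose $s$ and a subsequence so that both $A(sr_k)$ and $A(sr_k/2)$ converge to it. Then their orthogonal factors have the same limit, which contradicts \eqref{turn}. So no blow-up limit is a cone.

The dilates of a blow-up limit are blow-up limits, and so there are infinitely many. If a $C^1$ diffeomorphism mapped $\Sigma$ to a cone and $0$ to its vertex, the interface of every blow-up limit would be a cone, and so would its chambers. This proves (b).

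For (a), we minimize $J(E,B_2)$ among the partitions into four chambers that are equal to $M$ outside $B_1$. A minimizer exists, by compactness in $BV$ and the convexity of $\Phi$, and it is minimal in $B_1$. When $t$ tends to $0$, any limit $E$ of these minimizers solves the same problem for the area.

Let us check that $E=M$. We apply \eqref{flux} with $p_i=q_i$ and some $r\in(1,2)$. The area of the interface of $E$ in $B_r$ exceeds that of $X$ by $\frac12\int|\nu-n|^2$, so $\nu=n$ almost everywhere. Then the derivative of $\sum q_i\1_{E_i}$ is symmetric and nonnegative, and $\sum q_i\1_{E_i}$ is the gradient of a convex function $u$. After we add a constant, $u(x)=\max_i\la q_i,x\ra$ outside $B_1$. Thus $\la q_i,\cdot\ra$ is the only supporting affine function of $u$ with slope $q_i$. Hence $u=\max_i\la q_i,\cdot\ra$ everywhere, and $E=M$.

So the minimizers converge to $M$. By Lemma~\ref{tkkm}, they have a quadruple point in $B_1$ for $t$ small. This completes the proof of Theorem~\ref{tmain}. \qed

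\begin{thebibliography}{FHLS}

\bibitem[All]{All} W. K. Allard, A characterization of the area integrand, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

\bibitem[Alm]{Alm} F. J. Almgren, Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints, Mem. Amer. Math. Soc. 165 (1976).

\bibitem[vB]{vB} J. von Below, A characteristic equation associated to an eigenvalue problem on $c^2$-networks, Linear Algebra Appl. 71 (1985), 309--325.

\bibitem[Bo]{Bo} E. Bombieri, Regularity theory for almost minimal currents, Arch. Rational Mech. Anal. 78 (1982), 99--130.

\bibitem[Br]{Br} K. Brakke, Minimal cones on hypercubes, J. Geom. Anal. 1 (1991), 329--338.

\bibitem[CES]{CES} M. Colombo, N. Edelen and L. Spolaor, The singular set of minimal surfaces near polyhedral cones, J. Differential Geom. 120 (2022), 411--503.

\bibitem[D1]{D1} G. David, H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, Ann. Fac. Sci. Toulouse 18 (2009), 65--246.

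\bibitem[D2]{D2} G. David, $C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\R^n$, J. Geom. Anal. 20 (2010), 837--954.

\bibitem[D3]{D3} G. David, A local description of $2$-dimensional almost minimal sets bounded by a curve, arXiv:1901.10171.

\bibitem[DDT]{DDT} G. David, T. De Pauw and T. Toro, A generalization of Reifenberg's theorem in $\R^3$, Geom. Funct. Anal. 18 (2008), 1168--1235.

\bibitem[DG]{DG} C. De Lellis and F. Glaudo, Boundary Plateau laws I and II, arXiv:2610.37559 and arXiv:2610.37560.

\bibitem[DR]{DR} A. De Rosa, Lectures on existence and regularity of anisotropic minimal surfaces, arXiv:2608.10275.

\bibitem[Fa]{Fa} K. Falconer, The geometry of fractal sets, Cambridge University Press, 1985.

\bibitem[FHLS]{FHLS} J. Fischer, S. Hensel, T. Laux and T. Simon, Local minimizers of the interface length functional based on a concept of local paired calibrations, preprint, 2022.

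\bibitem[FPS]{FPS} V. Franceschi, A. Pratelli and G. Stefani, On the Steiner property for planar minimizing clusters. The anisotropic case, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[LM]{LM} G. Lawlor and F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. 166 (1994), 55--83.

\bibitem[Ma]{Ma} F. Maggi, Sets of finite perimeter and geometric variational problems, Cambridge University Press, 2012.

\bibitem[Ne]{Ne} M. H. A. Newman, Elements of the topology of plane sets of points, second edition, Cambridge University Press, 1951.

\bibitem[Si]{Si} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, J. Differential Geom. 38 (1993), 585--652.

\bibitem[Ta]{Ta} J. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, Ann. of Math. 103 (1976), 489--539.

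\end{thebibliography}

\end{document}
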